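\documentclass{amsart}
\usepackage{mathrsfs,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fF}{\mathfrak F}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Cp}{\mathrm{cap}}
\newcommand{\cd}{\check\partial}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Toeplitz operators for overdetermined systems]
{Toeplitz operators for overdetermined systems\\ on convex domains}
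\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the orthogonal projection onto the square integrable solutions of an arbitrary system of differential equations with constant coefficients on a convex domain of finite type in $\R^n$. We show that it commutes with the continuous functions modulo compact operators if, and only if, the kernel of the symbol varies slowly at infinity. This covers all hypoelliptic systems and all operators of constant rank. For hypoelliptic systems we characterize the Fredholm Toeplitz operators, and for homogeneous elliptic systems we compute the index from the compatibility complex. The homogeneous Arveson--Douglas theorem corresponds to one particular family of systems on the ball.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper deals with Toeplitz operators in which the Cauchy--Riemann equations are replaced by a general system $P(\partial)u=0$ with constant coefficients. Let $\Pi$ be the orthogonal projection onto the $L^2$-solutions on a bounded domain $\Omega\subset\R^n$. The symbolic calculus and the index theory of the operators $\Pi f\Pi$ rest on the compactness of the commutators $[\Pi,f]$, and we ask for which systems this compactness holds. We give a complete answer on a class of convex domains that includes all smooth ones of finite type: it holds precisely when the kernel of the matrix $P(\zeta)$ varies slowly at infinity (Theorem \ref{thm:main}). In particular, it holds for every overdetermined elliptic system, whatever the singularities and multiplicities of its complex characteristic variety. We then obtain a Fredholm criterion and Schatten class estimates (Theorem \ref{thm:toeplitz}) and, for homogeneous elliptic systems, an index formula (Theorem \ref{thm:index}).

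For holomorphic functions on strongly pseudoconvex domains the theory goes back to Venugopalkrishna \cite{Ven}, and the index formula to Boutet de Monvel \cite{BdM}. For convex domains see Fu and Straube \cite{FS}. Determined elliptic operators were treated by Baum, Douglas and Taylor \cite{BDT} in order one and by Fries \cite{Fri} in any order. The classical route to compactness is the following. If $P$ has order $\mu$ and $u$ is a solution, then $P(fu)$ involves only $\mu-1$ derivatives of $u$, so it suffices to solve the inhomogeneous equation with a gain of more than $\mu-1$ derivatives. For an overdetermined system this leads to Spencer's Neumann problem \cite{Spe}, for which such estimates are available only under additional hypotheses.

The difficulty is already present if one adds homogeneous equations $p_i(\partial_z)u=0$ to the Cauchy--Riemann system on the unit ball. Our question then becomes the conjecture of Arveson \cite{Arv} and Douglas \cite{Doug} on the essential normality of homogeneous quotient modules. After some twenty years, that conjecture was recently proved by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}; see also \cite{AGG}, \cite{DFT2}. These are the results closest to ours. They concern modules of holomorphic functions on the ball. The systems considered here need not be related to any complex structure, and the domains need not have any symmetry. To our knowledge, the question was open in this generality, even for first order elliptic systems on the ball. We do not use the Arveson--Douglas theorem; its homogeneous case reappears in Section \ref{sec:AD}.

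The main tool is Proposition \ref{prop:basic}. It bounds $\|\Pi g\|$ by the local distances of the Laplace transform of $g$ from the module generated by the rows of $P$. This is a version of the Ehrenpreis--Palamodov fundamental principle without loss of derivatives. The use of cochains with bounds follows H\"ormander \cite[Section 7.6]{Hor}, and the deformation of the Fourier inversion formula into the complex domain is in the spirit of Berndtsson and Passare \cite{BP}. The neighbourhoods on which distances are measured come from the Hessian of the logarithmic Laplace transform of $\Omega$, whose self-concordance was exploited by Bubeck and Eldan \cite{BE}. After rescaling, the local modules belong to one compact family. Theorems of Mumford and Douady then give uniform division estimates in a Koszul complex of the kind used by Spencer \cite{Spe} and Beilinson \cite{Bei}.

Section \ref{sec:2} collects facts on families of operators. Section \ref{sec:3} states the results and reduces them to estimates, which are established in Sections \ref{sec:4}--\ref{sec:6}. Two questions are left open: the case of strictly convex domains outside our class, and the index formula for non-homogeneous systems.

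\section{Families of operators in Hilbert spaces}\label{sec:2}

We shall deform projections in the strong topology only. This section records why the index survives such deformations.

\subsection{Compact families and the index}

A family $(B_s)$ of bounded operators, with $s$ in a compact interval, is called \emph{continuous} if $B_s$ and $B_s^*$ are strongly continuous in $s$. It is called \emph{compact} if, in addition, $\|B_{s_k}v_k\|\to0$ for all sequences $s_k$ and all weakly null sequences $v_k$. Equivalently, $B_s$ is a norm continuous function with compact values. The compact families form a closed ideal in the $C^*$-algebra of continuous families.

\begin{lemma}\label{lem:homotopy}
If a continuous family $(B_s)$ is invertible modulo compact families, then $\ind\,B_s$ is independent of $s$.
\end{lemma}
\begin{proof}
The index map of $K$-theory assigns to $(B_s)$ an element of the $K_0$-group of the ideal. Evaluation at $s$ sends it to $\ind\,B_s$, and all evaluations are homotopic.
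\end{proof}

\subsection{Graph projections}

Let $R:H_0\to H_1$ be closed and densely defined. For $0<s<\infty$ the orthogonal projection onto $\{(u,v)\mid Ru=sv\}$ is
\begin{equation}\label{eq:graph}
 G_s(R)=\begin{pmatrix}s^2(s^2+R^*R)^{-1}&sR^*(s^2+RR^*)^{-1}\\
 sR(s^2+R^*R)^{-1}&1-s^2(s^2+RR^*)^{-1}\end{pmatrix}.
\end{equation}
By the spectral theorem this extends to a continuous family on $[0,\infty]$, with
$$\mathrm{im}\,G_0(R)=\ker R\oplus\overline{\mathrm{im}\,R},\qquad \mathrm{im}\,G_\infty(R)=H_0\oplus0.$$
The range of $R$ need not be closed. For the use of graph projections in index theory see Elliott, Natsume and Nest \cite{ENN}.

\section{Toeplitz operators on convex domains}\label{sec:3}

From now on $\Omega\subset\R^n$, $n\ge2$, is open, bounded and convex, and $h(\eta)=\sup_{x\in\Omega}x\cdot\eta$ is its support function.

\subsection{The Bergman projection of a system}

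For $|\nu|=1$ and $t>0$ put $\Cp(\nu,t)=\{x\in\Omega\mid x\cdot\nu>h(\nu)-t\}$.

\begin{definition}\label{def:adm}
$\Omega$ is called \emph{admissible} if there are $C_1\ge1$ and $0<\varepsilon\le1/2$ such that, for all $\nu,\nu',t$,
\begin{itemize}
\item[(i)] $\mathrm{diam}\,\Cp(\nu,t)\le C_1t^\varepsilon$,
\item[(ii)] $\Cp(\nu',t)\subset\Cp(\nu,C_1t)$ whenever $\Cp(\nu',t)$ meets $\Cp(\nu,t)$.
\end{itemize}
\end{definition}

A domain with $C^2$ boundary of positive curvature is admissible with $\varepsilon=1/2$, because the normals of two intersecting caps differ by $O(t^{1/2})$. Every smooth convex domain whose boundary has finite order of contact with all lines is admissible, by Bruna, Nagel and Wainger \cite{BNW}. This includes all bounded convex domains with real analytic boundary.

Let $S=\C[z_1,\ldots,z_n]$, and let $S_k$ be the space of polynomials of degree at most $k$. Let $P$ be a matrix over $S$ with $N$ columns, and let $I\subset S^N$ be the module generated by its rows. We call $k\mapsto\dim(I\cap S_k^N)$ the \emph{Hilbert function} of $P$. The \emph{Bergman projection} $\Pi$ is the orthogonal projection onto
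$$H_P=\{u\in L^2(\Omega,\C^N)\mid P(\partial)u=0\}.$$
For $\zeta=\eta+i\xi\in\C^n$ let $\pi(\zeta)$ be the orthogonal projection of $\C^N$ onto $\ker P(\zeta)$, and put $V=\{\zeta\mid\pi(\zeta)\ne0\}$.

\begin{definition}
$P$ has \emph{slowly varying kernel} if, for every $R>0$,
\begin{equation}\label{eq:slow}
 \sup_{w\in\C^n,\,|w|\le R}\|\pi(i\xi+w)-\pi(i\xi)\|\longrightarrow0\qquad(\xi\in\R^n,\ |\xi|\to\infty).
\end{equation}
\end{definition}

There are two main classes of examples. Recall that $P$ is \emph{hypoelliptic} if $|\re\zeta|\to\infty$ as $\zeta\to\infty$ in $V$. Then both projections in \eqref{eq:slow} vanish for large $\xi$. Secondly, let $P$ be homogeneous and of constant rank on $\R^n\setminus0$. This rank is the maximal one on $\C^n$. Hence $\pi$ is continuous and homogeneous of degree $0$ on a conic neighbourhood of $i\R^n\setminus0$, and \eqref{eq:slow} follows.

\begin{theorem}\label{thm:main}
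Let $\Omega$ be admissible. For any $P$ the following are equivalent:
\begin{itemize}
\item[a)] $P$ has slowly varying kernel.
\item[b)] $[\Pi,f]$ is compact for every $f\in C(\Ob)$.
\item[c)] $[\Pi,\chi]$ is compact for some non-zero $\chi\in C^\infty_0(\Omega)$.
\end{itemize}
\end{theorem}

The implication from a) to b) is the case of a constant family in the next proposition, which is proved in Section \ref{sec:6}.

\begin{proposition}\label{prop:family}
Let $\Omega$ be admissible and $(\Pi_s)$ a continuous family. Suppose that, for $s$ in the interior of the parameter interval, $\Pi_s$ is the Bergman projection of a matrix $P^{(s)}$, and that these matrices have the same Hilbert function and satisfy \eqref{eq:slow} uniformly in $s$. Then $([\Pi_s,f])$ is a compact family for every $f\in C(\Ob)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to derive a) from c). Let $\varrho$ be the maximal rank of $P(\zeta)$. As $I$ contains a free module of rank $\varrho$, we can fix $l$ with
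\begin{equation}\label{eq:dim}
 \dim(I\cap S_l^N)>(\varrho-1)\dim S_l.
\end{equation}
Let $|\xi_k|\to\infty$ and $w_k\to w$. After passing to a subsequence, the spaces
$$\ker P(i\xi_k+w_k),\qquad\ker P(i\xi_k),\qquad\{p(\cdot+i\xi_k)\mid p\in I\cap S_l^N\}$$
converge in Grassmannians to spaces $E$, $E'$ and $Z$. We have to show that $E=E'$.

Let $v\in E$ be the limit of $v_k\in\ker P(i\xi_k+w_k)$. The solutions $u_k=e^{x\cdot(i\xi_k+w_k)}v_k$ tend weakly to zero, so c) gives $\|\Pi\chi u_k-\chi u_k\|\to0$. Thus $U_k=e^{-ix\cdot\xi_k}\Pi\chi u_k$ converges in $L^2$ to $\chi e^{x\cdot w}v$. Since $p(\partial+i\xi_k)U_k=0$ for $p\in I$, we find
$$(pv)(\partial)\big(\chi e^{x\cdot w}\big)=0\qquad\text{for all }p\in Z.$$
As $\chi\neq0$ has compact support, the scalar polynomial $pv$ vanishes. The same holds for $v\in E'$. Therefore $\dim Z\le(N-\dim(E+E'))\dim S_l$, and \eqref{eq:dim} gives $\dim(E+E')\le N-\varrho$. Both $E$ and $E'$ have dimension at least $N-\varrho$, so they coincide.
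\end{proof}

\subsection{Example: A segment in the boundary}

The hypothesis on $\Omega$ cannot be dropped. Let $n\ge3$, and suppose that $\partial\Omega$ contains a segment of length $l_0>0$. Choose coordinates in which it is parallel to the $x_3$-axis and lies in the supporting hyperplane with outer normal $(1,0,\ldots,0)$. Consider the elliptic system
$$(\partial_1+i\partial_2)u=\partial_3u=\ldots=\partial_nu=0$$
and its solutions $u_\lambda=e^{\lambda(x_1+ix_2)}$, $\lambda>0$. Let $l(x)$ be the length of the chord through $x$ in the $x_3$-direction. Solutions are constant on these chords, so
$$\|(1-\Pi)x_3u_\lambda\|^2\ge\frac1{12}\int_\Omega l^2|u_\lambda|^2dx\ge\frac{l_0^2}{48\cdot2^n}\|u_\lambda\|^2.$$
For the last inequality, apply the homothety with ratio $1/2$ about a point of the segment: it maps $\Omega$ into $\{l\ge l_0/2\}$ and does not decrease $x_1$. Since $u_\lambda/\|u_\lambda\|$ tends weakly to zero as $\lambda\to\infty$, the commutator $[\Pi,x_3]$ is not compact.

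\subsection{Fredholm property and index}

For a continuous $k\times k$ matrix function $f$ on $\Ob$, let $T_f$ be the operator $\Pi f$ on $H_P\otimes\C^k$. If $\Omega$ is admissible and $\eta\ne0$, then $x\cdot\eta$ attains its maximum on $\Ob$ at a single point $x(\eta)$. For hypoelliptic $P$, let $X\subset\partial\Omega$ be the set of limit points of $x(\re\zeta)$ as $\zeta\to\infty$ in $V$. The following theorem is proved in Section \ref{sec:6}.

\begin{theorem}\label{thm:toeplitz}
Let $\Omega$ be admissible and $P$ hypoelliptic.
\begin{itemize}
\item[a)] $T_f$ is compact if, and only if, $f$ vanishes on $X$. It is Fredholm if, and only if, $f$ is invertible on $X$.
\item[b)] Suppose that $|\zeta|\le C(1+|\re\zeta|)$ on $V$ and that $d=\dim_\C V\ge1$. Then, for $f\in C^\infty(\R^n)$, the commutator $[\Pi,f]$ belongs to the Schatten class $\mathscr L^p$ for all $p>2d(1-\varepsilon)/\varepsilon$. For boundaries of positive curvature this means $p>2d$.
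\end{itemize}
\end{theorem}

Call $P$ \emph{homogeneous elliptic} if each of its rows is homogeneous and $P(i\xi)$ is injective for real $\xi\ne0$. A finite free resolution of $M=S^N/I$, with matrices $P_0,P_1,\ldots$ acting on rows, gives the symbol sequence of a compatibility complex,
$$0\longrightarrow\C^{N_0}\xrightarrow{P_0(i\xi)}\C^{N_1}\xrightarrow{P_1(i\xi)}\ldots\longrightarrow\C^{N_e}\longrightarrow0.$$
It is exact for $\xi\ne0$, because $M$ is supported in $V$. It thus defines a class $[M]\in K(\R^n)$, where $K$-theory has compact supports. By the comparison theorem and the horseshoe lemma, $[M]$ is independent of the resolution and additive in short exact sequences. A matrix function $f$ which is invertible on $\partial\Omega$ defines a class $[f]\in K(\Omega)$.

\begin{theorem}\label{thm:index}
Let $\Omega$ be admissible, $P$ homogeneous elliptic, and $f$ invertible on $\partial\Omega$. Then
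$$\ind\,T_f=\ind_t\big([f]\cdot[M]\big),$$
where $\ind_t:K(\Omega\times\R^n)\to\Z$ is the topological index of Atiyah and Singer.
\end{theorem}

Hence the index vanishes for odd $n$. For even $n$ both classes are integers by Bott periodicity, and the index is their product, up to a sign depending only on $n$ and the orientation conventions.

In the proof we use the theorem of Ehrenpreis, Malgrange and Palamodov: $C^\infty(\Omega')$ is an injective $S$-module for every convex open set $\Omega'$, cf.\ \cite[Theorem 7.6.13]{Hor}. We also use that, for any system with homogeneous rows, the solutions smooth on a convex neighbourhood of $\Ob$ are dense in the $L^2$-solutions. This follows by dilation and mollification.

\subsubsection{Reduction to a first order complex}

For large $l$ the truncation $M_{\ge l}$ of the graded module $M$ has a free resolution by matrices $P_0,P_1,\ldots$ of linear forms \cite{EG}. Let the rows of $Q$ be homogeneous of degree $l$ and represent the corresponding generators of $M_{\ge l}$. Let $R:H_P\to H_{P_0}$ be the maximal realization of $Q(\partial)$. By the two facts just recalled, $R$ has dense domain and dense range. Its kernel consists of polynomials of degree less than $l$.

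Extended by zero, $G_s=G_s(R)$ is the Bergman projection of the system $P(\partial)u=0$, $Q(\partial)u=sv$. For $0<s<\infty$ these systems differ by a constant change of the unknowns, and all have the same set $V$. So Proposition \ref{prop:family} applies on $[0,\infty]$. Moreover, $(\chi G_s)$ is a compact family for $\chi$ of compact support in $\Omega$, by interior regularity in $H_P\oplus H_{P_0}$. Hence $G_sfG_s+1-G_s$ is invertible modulo compact families. Comparing $s=0$ with $s=\infty$ by Lemma \ref{lem:homotopy}, we see that $T_f$ has the same index on $H_P$ and on $H_{P_0}$.

The composition factors of $M/M_{\ge l}$ are copies of $S/(z_1,\ldots,z_n)$. Their class vanishes, since the Koszul complex of $i\xi$ is homotopic to that of $i\xi+(1,0,\ldots,0)$, which is exact everywhere. Thus $[M]=[M_{\ge l}]$. We may therefore assume that $P=P_0$ and that all $P_j$ are linear.

\subsubsection{The proof of Theorem \ref{thm:index}}

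Let $\cH=\bigoplus_jL^2(\Omega,\C^{N_j})=\cH^+\oplus\cH^-$, split according to the parity of $j$. Let $\cP$ be the direct sum of the maximal realizations of the $P_j(\partial)$. Then $\cP^2=0$, and $D=\cP+\cP^*$ is self-adjoint \cite{BL} and elliptic in the interior. By the two facts above, the range of $\cP$ is dense in its kernel in all positive degrees. So the part $D^+:\cH^+\to\cH^-$ has kernel $H_P$ and dense range.

Now put $G_s=G_s(D^+)$. In view of \eqref{eq:graph} and the identities
\begin{align*}
 s^2(s^2+D^2)^{-1}&=s^2(s^2+\cP^*\cP)^{-1}+s^2(s^2+\cP\cP^*)^{-1}-1,\\
 sD(s^2+D^2)^{-1}&=s\cP(s^2+\cP^*\cP)^{-1}+s\cP^*(s^2+\cP\cP^*)^{-1},
\end{align*}
the entries of $G_s$ are linear combinations of the identity and of entries of the Bergman projections of the systems $P_j(\partial)u=sv$. These systems satisfy \eqref{eq:slow} uniformly in $s$. Indeed, $P_j$ is homogeneous and has constant rank outside $V$. For bounded $w$ and large $\xi$ we can thus write $P_j(i\xi+w)E_1=E_2P_j(i\xi)$ with $E_1,E_2=1+O(|\xi|^{-1})$, and $E_1\oplus E_2$ maps one kernel onto the other for every $s$. By Proposition \ref{prop:family}, $(G_s)$ commutes with $C(\Ob)$ modulo compact families.

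Let $E$ be the projection onto $\cH^-$, and restrict to $0\le s\le1$. Then $G_s-E$ is uniformly bounded from $\cH$ to the domain of $D$. By interior regularity and Rellich's theorem, $(\chi(G_s-E))$ is a compact family for $\chi\in C_0^\infty(\Omega)$. We may assume that $f$ is smooth. Fix such a $\chi$ with $0\le\chi\le1$, and $0<c\le1$, so that $f^*f$ and $ff^*$ are at least $c(1-\chi^2)$. Consider
$$B_s=\begin{pmatrix}G_sfG_s&-G_sE\\EG_s&Ef^*E\end{pmatrix}\quad\text{on}\quad(\mathrm{im}\,G_s\oplus\mathrm{im}\,E)\otimes\C^k,$$
extended by the identity to $(\cH\oplus\cH)\otimes\C^k$. On the displayed subspace, and modulo compact families,
$$B_s^*B_s\equiv\begin{pmatrix}f^*fG_s+G_sEG_s&0\\0&ff^*E+EG_sE\end{pmatrix}.$$
In the quotient algebra we have $G_sEG_s\ge\chi^2G_sEG_s=\chi^2G_s$, and likewise $EG_sE\ge\chi^2E$. Hence $B_s^*B_s\ge c$ there, and similarly $B_sB_s^*\ge c$. Lemma \ref{lem:homotopy} gives $\ind\,B_0=\ind\,B_1$. Since $\mathrm{im}\,G_0=H_P\oplus\cH^-$, the operator $B_0$ is the direct sum of $T_f$, the invertible matrix $\left(\begin{smallmatrix}f&-1\\1&f^*\end{smallmatrix}\right)$ and an identity. Thus $\ind\,T_f=\ind\,B_1$.

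Let $A:\cH^+\to\cH^-$ be the restriction of
\begin{equation}\label{eq:BJ}
 D(1+D^2)^{-1/2}=\frac1\pi\int_0^\infty\big((D+is)^{-1}+(D-is)^{-1}\big)dt,\qquad s=\sqrt{1+t^2}.
\end{equation}
We argue as Baaj and Julg \cite{BJ}. Smooth functions on $\Ob$ preserve the domain of $D$ and have bounded commutators with $D$. Their commutators with the integrand therefore have norm $O(s^{-2})$, and we have just seen that they are compact. Hence $A$ commutes with $C(\Ob)$ modulo compact operators. So does $(1+D^2)^{-1/2}$, by functional calculus. Identifying $\cH^+$ with $\mathrm{im}\,G_1$ through the isometry $u\mapsto((1+D^2)^{-1/2}u,Au)$, we find that $B_1$ has the same index as
\begin{equation}\label{eq:theta}
 \begin{pmatrix}f&-\theta A^*\theta\\\theta A\theta&f^*\end{pmatrix}
\end{equation}
with $\theta=1$. Move $\theta$ linearly to a function in $C_0^\infty(\Omega)$ with values in $[0,1]$ which equals $1$ on $\mathrm{supp}\,\chi$. As $\chi(1-A^*A)$ and $\chi(1-AA^*)$ are compact, the previous computation shows that \eqref{eq:theta} remains Fredholm.

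Finally, let $D_0$ be the self-adjoint operator on $\R^n$ with the same differential expression as $D$. Then
$$\theta(D\pm is)^{-1}-(D_0\pm is)^{-1}\theta=(D_0\pm is)^{-1}[D_0,\theta](D\pm is)^{-1}$$
is compact with norm $O(s^{-2})$. By \eqref{eq:BJ}, we may replace $A$ in \eqref{eq:theta} by the corresponding Fourier multiplier. The result is an elliptic pseudodifferential operator of order zero, which is a multiplication outside a compact subset of $\Omega$. Its principal symbol is the standard representative of $[f]\cdot[M]$. The index theorem \cite{AS} completes the proof.\qed

\subsection{Example: Homogeneous quotient modules}\label{sec:AD}

Let $\Omega$ be the unit ball of $\C^m$, and consider the system $\bar\partial u=0$, $p_1(\partial_z)u=\ldots=p_k(\partial_z)u=0$ with homogeneous $p_i$. Then $V$ is linearly isomorphic to the common zero set of the $p_i$; assume that its dimension $d$ is positive. The Bergman and Fischer inner products are proportional in each degree. Hence $H_P$ is the orthogonal complement, in the Bergman space, of the ideal generated by the polynomials $\overline{p_i(\bar z)}$. Since $T_{fg}-T_fT_g=\Pi f(1-\Pi)g\Pi$, Theorem \ref{thm:toeplitz}.b) shows that $[T_{z_i},T_{z_j}^*]\in\mathscr L^p$ for $p>d$. This is the homogeneous Arveson--Douglas theorem for the Bergman module, cf.\ \cite{BD}, \cite{DFT1}.

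\section{The Laplace transform on a convex domain}\label{sec:4}

In this section we cover $\C^n$ by ellipsoids adapted to the admissible domain $\Omega$. Nothing here depends on $P$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\subsection{The adapted metric}

Let $\varphi(\eta)=\log\int_\Omega e^{x\cdot\eta}dx$. The probability density $p_\eta(x)=e^{x\cdot\eta-\varphi(\eta)}1_\Omega(x)$ has mean $m(\eta)=\nabla\varphi(\eta)$ and covariance $\varphi''(\eta)$. Write $\varphi''=LL^T$, with $L=L(\eta)$ lower triangular with positive diagonal, and put
$$\Delta=\det L,\qquad Y(x,\eta)=L^{-1}(x-m(\eta)),\qquad|v|_\eta=|L^Tv|\quad(v\in\C^n).$$
The density $y\mapsto\Delta\,p_\eta(m+Ly)$ is log-concave, with mean zero and identity covariance. Such densities are bounded above, and bounded below on a ball about the origin, with constants depending only on $n$ \cite[Theorem 5.14]{LV}. By log-concavity and the total mass being one, they then decay at a uniform exponential rate. So there is $c_0>0$ with
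\begin{equation}\label{eq:LV}
 c_0\,1_{\{|Y|\le c_0\}}\le\Delta\,p_\eta(x)\le Ce^{-c_0|Y|}.
\end{equation}

\begin{lemma}\label{lem:metric}
There is $r>0$ such that the following holds.
\begin{itemize}
\item[a)] For $x\in\Omega$ we have $e^{x\cdot\eta-h(\eta)}\asymp\Delta\,p_\eta(x)$ and $0\le h(\eta)-x\cdot\eta\le C(1+|Y|)$.
\item[b)] $L^{-1}\partial_vm=L^Tv$ and $\|L^{-1}\partial_vL\|\le C|v|_\eta$ for real $v$. If $|\eta'-\eta|_\eta\le r$, then $\frac12|\cdot|_\eta\le|\cdot|_{\eta'}\le2|\cdot|_\eta$ and $|Y(m(\eta),\eta')|\le C$.
\item[c)] $m:\R^n\to\Omega$ is a diffeomorphism with Jacobian $\Delta^2$. For $x\in\Omega$ and $r_0=\min(c_0/2,r/16)$, the set $\{\eta\mid|Y(x,\eta)|\le r_0\}$ is compact, and the integral of $\Delta$ over it is bounded independently of $x$.
\item[d)] $\mathrm{vol}\,\Cp(\eta/|\eta|,s/|\eta|)\le Cs^n\Delta$ for $s\ge1$. Moreover, $\|L\|\le C(1+|\eta|)^{-\varepsilon}$ and $\|L^{-1}\|\le C(1+|\eta|)^n$.
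\end{itemize}
\end{lemma}
\begin{proof}
a) By \eqref{eq:LV}, $e^{(x-m)\cdot\eta}=p_\eta(x)/p_\eta(m)\asymp\Delta\,p_\eta(x)\le C$ on $\Omega$. Hence $0\le h(\eta)-m\cdot\eta\le C$. Since $\Omega$ contains $\{|Y|\le c_0\}$, this implies $|\eta|_\eta\le C$. Both claims follow.

b) The first formula is clear. The matrix $\Lambda=L^{-1}\partial_vL$ is lower triangular, and
$$\Lambda+\Lambda^T=L^{-1}(\partial_v\varphi'')L^{-T}=\int YY^T(Y\cdot L^Tv)\,p_\eta\,dx$$
is $O(|v|_\eta)$ by \eqref{eq:LV}. This bounds $\Lambda$. Along $\eta_t=\eta+t(\eta'-\eta)$ we get $|\frac d{dt}|v|_{\eta_t}|\le C|\eta'-\eta|_{\eta_t}|v|_{\eta_t}$. Apply this first to $v=\eta'-\eta$ and then to any $v$; for small $r$ the comparison of norms follows. Integrating the formula for $\partial_vm$ gives the last claim.

c) For $x\in\Omega$ the function $\psi(\eta)=\varphi(\eta)-x\cdot\eta$ is strictly convex and tends to infinity, so $x=m(\eta_x)$ for exactly one $\eta_x$. Let $|Y(x,\eta)|\le r_0$. By b), $\psi(\eta')-\psi(\eta)\ge r^2/8-r_0r>0$ whenever $|\eta'-\eta|_\eta=r$. Thus $|\eta_x-\eta|_\eta<r$. So $\Delta(\eta)\asymp\Delta(\eta_x)$, and $\eta$ lies in the ellipsoid $|\eta-\eta_x|_{\eta_x}\le2r$, which has volume $C/\Delta(\eta_x)$.

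d) For $s=1$ the volume bound follows by integrating the first claim of a). For $s>1$ use a homothety about $x(\eta)$. Taking $s$ proportional to $|\eta|$ gives $\Delta\ge c(1+|\eta|)^{-n}$. By a), the ellipsoid $\{|Y|\le c_0\}$ lies in a cap of depth $C/|\eta|$, so Definition \ref{def:adm}.(i) bounds $\|L\|$. Finally, $\|L^{-1}\|\le\|L\|^{n-1}/\Delta$.
\end{proof}

\begin{lemma}\label{lem:shell}
If $\Sigma$ is the unit ball of $\R^n$ or a shell $\{T\le|\eta|\le2T\}$ with $T\ge1$, then $\int_\Sigma e^{x\cdot\eta-h(\eta)}\Delta\,d\eta\le C$, uniformly in $x\in\Omega$ and $T$.
\end{lemma}
\begin{proof}
Only the shells need a proof. For $s\ge1$ let $\Sigma_s=\{\eta\in\Sigma\mid|Y(x,\eta)|\le s\}$. If this set is not empty, let $\eta_0$ minimize $\Delta$ on it. For $\eta\in\Sigma_s$, both $x$ and $m(\eta)$ lie in $\Cp(\eta/|\eta|,Cs/T)$, by Lemma \ref{lem:metric}.a). Definition \ref{def:adm}.(ii) gives $m(\Sigma_s)\subset\Cp(\eta_0/|\eta_0|,C_1Cs/T)$. By parts c) and d) of that lemma,
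$$\int_{\Sigma_s}\Delta\,d\eta\le\Delta(\eta_0)^{-1}\,\mathrm{vol}\,m(\Sigma_s)\le Cs^n.$$
Since $e^{x\cdot\eta-h(\eta)}\le Ce^{-c_0|Y|}$, summation over $s=1,2,\ldots$ proves the claim.
\end{proof}

\subsection{Cells}\label{sec:cells}

We regard functions of $\eta$ as functions of $\zeta=\eta+i\xi$, and write $m_a$, $L_a$, $\Delta_a$, $|\cdot|_a$ for their values at $a\in\C^n$. Put
$$B_a(t)=\{\zeta\mid|\zeta-a|_a<t\},\qquad\|F\|_{a,t}=\sup_{B_a(t)}e^{-h}|F|.$$
The \emph{cell} $B_a=B_a(r)$ has volume $c\Delta_a^{-2}$. By Lemma \ref{lem:metric}.a) and b),
\begin{equation}\label{eq:weight}
 e^{-h}\asymp|e^{-m_a\cdot\zeta}|\quad\text{and}\quad\Delta\asymp\Delta_a\quad\text{on }B_a.
\end{equation}

Given $0<\rho<r/100$, choose a maximal set $\cA\subset\C^n$ for which the sets $B_a(\rho/8)$, $a\in\cA$, are disjoint. By Lemma \ref{lem:metric}.b), the $B_a(\rho)$ cover $\C^n$. Comparing volumes shows that every cell meets a bounded number of the cells $B_a$, $a\in\cA$. We obtain a partition of unity $\chi_a\in C_0^\infty(B_a(2\rho))$ with $|\partial_v\chi_a|\le C|v|_a$. These bounds depend on $\rho$, which is fixed in Section \ref{sec:cochains}.

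For $g\in L^2(\Omega,\C^N)$ let $g^*$ be its conjugate transpose, and define
$$\wh g(\zeta)=\int_\Omega e^{x\cdot\zeta}g(x)^*dx,\qquad q_a(g)=\int_{B_a}|\wh g|^2e^{-2h}\Delta\,d\xi d\eta.$$
Since $\int_\Omega e^{2(x\cdot\eta-h)}dx\le C\Delta$, each $q_a$ is the quadratic form of a positive operator whose trace is bounded independently of $a$. The mean value inequality and \eqref{eq:weight} give
\begin{equation}\label{eq:mean}
 \Delta_a^{-1}\|\wh g\|^2_{a,3r/4}\le Cq_a(g).
\end{equation}
By Plancherel's theorem and Lemma \ref{lem:shell}, for $\Sigma$ as in that lemma,
\begin{equation}\label{eq:planch}
 \int_\Sigma\int_{\R^n}|\wh g|^2e^{-2h}\Delta\,d\xi d\eta
 =(2\pi)^n\int_\Omega|g|^2\int_\Sigma e^{2(x\cdot\eta-h)}\Delta\,d\eta dx\le C\|g\|^2.
\end{equation}

\section{Complexes of polynomial modules}\label{sec:5}

Let $\cO$ be the sheaf of holomorphic functions of $\zeta$. For row vectors we write $F\equiv F'$ if all germs of $F-F'$ lie in $\cO I$. For an entire row vector $F$ put
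$$\dist_a(F)=\min\big\{\|F'\|_{a,r/2}\;\big|\;F'\equiv F\text{ on }B_a(r/2)\big\}.$$
The minimum exists by Montel's theorem, since the sections of $\cO I$ form a closed space. The aim of this section is the following estimate.

\begin{proposition}\label{prop:basic}
There are $\rho$ and $C$, depending only on $\Omega$, $N$ and the Hilbert function of $P$, such that
$$\|\Pi g\|^2\le C\sum_{a\in\cA}\Delta_a^{-1}\,\dist_a(\wh g)^2\qquad\text{for all }g\in C_0^\infty(\Omega,\C^N).$$
\end{proposition}

\subsection{Uniform division}

Let $\fF$ be the set of all sequences $J=(J_k)_{k\ge0}$ of subspaces $J_k\subset S_k^N$ with $\dim J_k=\dim(I\cap S_k^N)$ and $S_1J_k\subset J_{k+1}$. It is closed in a product of Grassmannians, hence compact. It contains $(I\cap S_k^N)_k$ and is invariant under affine changes of $z$. Let $\Lambda^p$ be the space of constant $p$-forms in $dx_1,\ldots,dx_n$, and put $dx=dx_1\wedge\ldots\wedge dx_n$. For $J\in\fF$ and $l\ge0$ consider the complex
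$$0\longrightarrow\cC^0_J\xrightarrow{\ \delta\ }\ldots\xrightarrow{\ \delta\ }\cC_J^n\longrightarrow0,\qquad
\cC^p_J=\cO\otimes\Lambda^p\otimes(S^N_{l+p}/J_{l+p}),$$
where $\delta=\sum_j(z_j-\zeta_j)\,dx_j\wedge$. For $J_k=I\cap S_k^N$ we omit the subscript.

\begin{lemma}\label{lem:exact}
There is $l$ such that, for all $J\in\fF$, this complex of sheaves is exact in the positions $p<n$. Moreover, a germ $F(\zeta,z)\,dx$ of $\cC^n$ lies in the image of $\delta$ if, and only if, $F(\zeta,\zeta)\equiv0$.
\end{lemma}
\begin{proof}
Homogenization with a variable $z_0$ turns $\bigoplus J_k$ into a graded submodule of $\C[z_0,\ldots,z_n]^N$. Let $\mathcal J\subset\cO_{\mathbb P^n}^N$ be the associated sheaf and $\cQ$ the quotient. By Mumford's theorem \cite[Lecture 14]{Mum}, \cite{Nit}, the coherent subsheaves of $\cO_{\mathbb P^n}^N$ with a given Hilbert polynomial have bounded regularity. So there is $l$, independent of $J$, such that $\mathcal J(k)$ and $\cQ(k)$ have no higher cohomology for $k\ge l$. Enlarge $l$ so that the Hilbert function equals the Hilbert polynomial for $k\ge l$. For these $k$ the inclusion $J_k\subset H^0(\mathcal J(k))$ is an equality, and $H^0(\cQ(k))=S_k^N/J_k$.

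On $\mathbb P^n\times\C^n$ take the algebraic Koszul complex of the sections $z_j-\zeta_jz_0$, with terms $\Lambda^p\otimes\cQ(l+p)$. It is exact near $z_0=0$. Where $z_0=1$, the $z_j-\zeta_j$ form a regular sequence on the pull-back of $\cQ$, being monic in distinct variables $\zeta_j$. Hence the complex resolves the sheaf $\cQ|_{\C^n}$, placed on the graph $z=\zeta$. Neither this sheaf nor the terms have higher direct images on $\C^n$, so the direct image is again a resolution. Passing to analytic sheaves preserves exactness, and gives both claims.
\end{proof}

We fix this $l$. The spaces $\Lambda^p\otimes S_k^N$ carry the Euclidean norm of the coefficients, and their quotients the quotient norm.

\begin{lemma}\label{lem:division}
For $t>0$ there are $0<t'<t$ and $C$ with the following property. Let $J\in\fF$ and $p<n$, and let $y$ be a bounded section of $\cC_J^{p+1}$ on $\{|\zeta|<t\}$ whose germs lie in the image of $\delta$. Then $y=\delta y'$ on $\{|\zeta|<t'\}$, with $\sup|y'|\le C\sup|y|$.
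\end{lemma}
\begin{proof}
By compactness it suffices to treat all $J$ near a given $J^0$. We use Douady's theorem on privileged neighbourhoods \cite[\S7]{Doua}. It states that, given a finite free resolution of a coherent sheaf near a point, there are arbitrarily small compact polycylinders $Z$, with that point in the interior, such that the sections continuous on $Z$ and holomorphic inside form an exact sequence of Banach spaces with closed complemented ranges. By Lemma \ref{lem:exact} this applies to $\cC_{J^0}$ at $0$. We obtain $Z\subset\{|\zeta|<t\}$ and bounded operators $\Gamma$ of degree $-1$ on these Banach spaces, with $\delta\Gamma+\Gamma\delta=1$ in the positions $p<n$.

For $J$ near $J^0$, identify $S_k^N/J_k$ with the orthogonal complement of $J_k^0$, $l\le k\le l+n$. The differential $\delta_J$ then depends continuously on $J$. Hence $W=\delta_J\Gamma+\Gamma\delta_J$ is invertible in the positions $p<n$, with $\|W^{-1}\|\le2$, and it commutes with $\delta_J$. By Cartan's Theorem B, $y=\delta_Jy_0$ for some $y_0$ on $\{|\zeta|<t\}$. On $Z$ we have $y_0=\delta_JW^{-1}\Gamma y_0+W^{-1}\Gamma y$. So $y'=W^{-1}\Gamma y$ is as required.
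\end{proof}

We transfer this to the cells. At a point $\zeta$, let $e_1,\ldots,e_n$ be the components of $L^{-1}(dx_1,\ldots,dx_n)^T$. Expand the elements of $\Lambda^p\otimes S^N_{l+p}$ as
\begin{equation}\label{eq:basis}
 y=\sum_{\gamma,\beta}y_{\gamma\beta}\,\big(L^T(z-\zeta)\big)^\gamma e_{\beta_1}\wedge\ldots\wedge e_{\beta_p},\qquad y_{\gamma\beta}\in\C^N.
\end{equation}
Let $|y|_\zeta$ be the Euclidean norm of the coefficients, and use the same notation for the quotient norm on the fibre of $\cC^p$. In particular, $|F\,dx|_\zeta=\Delta|F|$ before passing to the quotient. For sections of $\cC^p$ we define $\|y\|_{a,t}$ with these norms. They satisfy $|\cdot|_\zeta\asymp|\cdot|_a$ on $B_a$.

The substitution $z\mapsto a+L_a^{-T}z$, $\zeta\mapsto a+L_a^{-T}\zeta$, $x\mapsto L_ax$ preserves $\delta$. It turns $\cC$ into some $\cC_J$ with $J\in\fF$, and $|\cdot|_a$ into the standard norm. Apply Lemma \ref{lem:division} to $e^{-m_a\cdot\zeta}y$ and use \eqref{eq:weight}. For $t\le r$, we find that every locally $\delta$-exact section $y$ on $B_a(t)$ can be written as
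\begin{equation}\label{eq:division}
 y=\delta y'\ \text{ on }B_a(t'),\qquad\|y'\|_{a,t'}\le C\|y\|_{a,t},
\end{equation}
with $t'$ and $C$ independent of $a$.

\subsection{Cochains with bounds}\label{sec:cochains}

A \emph{$k$-simplex} is a tuple $\sigma=(a_0,\ldots,a_k)$ in $\cA$ such that the sets $B_{a_i}(2\rho)$ have a common point. A \emph{$k$-cochain of radius $t$} assigns to each $\sigma$ a section of $\cC^p$ on $B_{a_0}(t)$. If $100\rho\le t\le r$, then $B_{a_0}(t/8)\subset B_{a_i}(t)$ for all $i$. So the \v Cech coboundary $\cd$ of a cochain of radius $t$ has radius $t/8$.

\begin{lemma}\label{lem:cochain}
If $\rho$ is small enough, the following holds for every entire row vector $F$. There are $k$-cochains $c_k$ with values in $\cC^{n-k}$ and $b_k$ with values in $\cC^{n-k-1}$, $0\le k\le n$, such that $b_n=0$ and
\begin{gather*}
 c_0=F\,dx+\delta b_0,\qquad c_k=\cd b_{k-1}+(-1)^k\delta b_k\quad(k\ge1),\\
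 \|c_k(\sigma)\|_{a_0,2\rho}\le C\Delta_{a_0}\max_i\dist_{a_i}(F),\qquad
 \|b_k(\sigma)\|_{a_0,2\rho}\le C\Delta_{a_0}\max_i\|F\|_{a_i,r/2}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $c_0(a)=F_a\,dx$, where $F_a$ realizes $\dist_a(F)$. By Lemma \ref{lem:exact}, $c_0-F\,dx$ is locally $\delta$-exact, and \eqref{eq:division} yields $b_0$.

Suppose that $b_{k-1}$ and $c_{k-1}$ have been found. Applying $\cd$ to the formula for $c_{k-1}$ gives $\delta\cd b_{k-1}=\pm\cd c_{k-1}$. By \eqref{eq:division} there is $c_k$ with $\delta c_k=\delta\cd b_{k-1}$, and $c_k(\sigma)$ is bounded by the values of $c_{k-1}$ on the faces of $\sigma$. The difference $c_k-\cd b_{k-1}$ is $\delta$-closed in position $n-k<n$. By Lemma \ref{lem:exact} it is locally $\delta$-exact, and it vanishes if $k=n$. So \eqref{eq:division} yields $b_k$.

The radius, initially $r/2$, is reduced finitely many times, in a way that does not depend on $\rho$. We choose $\rho$ less than one hundredth of the final radius.
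\end{proof}

\subsection{The proof of Proposition \ref{prop:basic}}

Fix $u\in H_P$, and apply Lemma \ref{lem:cochain} to $F=\wh g$. Since $g\in C_0^\infty(\Omega,\C^N)$, the function $e^{-h}|F|$ decays faster than any power of $|\zeta|$. We shall express $(u,g)$ through the cochains $c_k$.

For a local section $y$ of $\cC^p$ define a current on an open subset of $\Omega\times\C^n$ by
$$\Theta y=e^{-x\cdot\zeta}\big(y(\zeta,\partial)u\big)(x)\wedge d\zeta_1\wedge\ldots\wedge d\zeta_n.$$
This is well defined because $I$ annihilates $u$. As $y$ is holomorphic, $d\Theta y=\Theta\delta y$. For a $k$-cochain $c$ put
$$\Theta c=\sum_\sigma\chi_{a_0}\,d\chi_{a_1}\wedge\ldots\wedge d\chi_{a_k}\wedge\Theta(c(\sigma)).$$
From $\sum\chi_a=1$ we get $d\Theta c=\Theta\cd c+(-1)^k\Theta\delta c$. With $\alpha=\sum_k\Theta c_k$ and $\beta=\sum_k\Theta b_k$, Lemma \ref{lem:cochain} therefore gives
\begin{equation}\label{eq:cohom}
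 \alpha=\Theta(F\,dx)+d\beta.
\end{equation}

Choose $\kappa\in C_0^\infty(\{|y|<r_0\})$ with integral one, and let
$$\tau=\kappa(Y)\,dY_1\wedge\ldots\wedge dY_n.$$
This is a closed form on $\Omega\times\C^n$, and its support is compact over compact subsets of $\C^n$. We work in the coframe formed by the $e_j$ and the components of $L^Td\eta$ and $L^Td\xi$. By Lemma \ref{lem:metric}.b),
$$dY=e-L^Td\eta-(L^{-1}dL)Y,$$
and the coefficients of $\tau$ are finite sums of terms $\kappa(Y)Y^\gamma$ multiplied by bounded functions of $\eta$. On the support of $\tau$ we have $|e^{-x\cdot\zeta}|\asymp e^{-h}$.

\subsubsection{The inversion formula}

Up to a constant of modulus one, $\Theta(F\,dx)\wedge\tau$ is the integrable density
$$e^{-x\cdot\zeta}F(\zeta)u(x)\,\kappa(Y)\det(\partial_\eta Y)\,dxd\xi d\eta.$$
Integration in $\xi$ replaces $e^{-x\cdot\zeta}F(\zeta)$ by $(2\pi)^ng(x)^*$. By Lemma \ref{lem:metric}.c), the map $Y(x,\cdot)$ is proper over the ball $\{|y|<r_0\}$, so the $\eta$-integral of $\kappa(Y)\det(\partial_\eta Y)$ is its degree. Its only zero is $\eta_x$, where $\partial_\eta Y=-L^T$. Hence the degree is $(-1)^n$, and
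\begin{equation}\label{eq:inversion}
 \Big|\int\Theta(F\,dx)\wedge\tau\Big|=(2\pi)^n|(u,g)|.
\end{equation}

\subsubsection{The estimate}

Expand the representatives of minimal norm of the $c_k(\sigma)$ as in \eqref{eq:basis}, and use
$$e^{-x\cdot\zeta}\big(L^T(\partial-\zeta)\big)^\gamma u=(L^T\partial)^\gamma(e^{-x\cdot\zeta}u).$$
For fixed $\eta$ the operator $L^T\partial$ is the gradient with respect to $Y$, and we move it onto $\tau$ by integration by parts. In our coframe the $d\chi_a$ have bounded coefficients, the form $d\zeta_1\wedge\ldots\wedge d\zeta_n$ has coefficients $O(\Delta^{-1})$, and the volume form is $\Delta\,dxd\xi d\eta$. Consequently, the $x$-integral of $\alpha\wedge\tau$ is a sum of a bounded number of densities $\omega U\,d\xi d\eta$ with
$$|\omega(\zeta)|\le Ce^h\Delta\max_{a:\,\zeta\in B_a(2\rho)}\dist_a(F),\qquad
U(\zeta)=\int_\Omega\kappa_1(Y)e^{-x\cdot\zeta}u_j(x)\,dx.$$
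Here $u_j$ is a component of $u$, and $\kappa_1$ belongs to a fixed finite subset of $C_0^\infty(\{|y|<r_0\})$. Plancherel's theorem and Lemma \ref{lem:metric}.c) give
$$\iint|U|^2e^{2h}\Delta\,d\xi d\eta\le C\int_\Omega|u(x)|^2\int_{|Y(x,\eta)|\le r_0}\Delta\,d\eta dx\le C\|u\|^2.$$
By the Cauchy--Schwarz inequality, and since $B_a$ has volume $c\Delta_a^{-2}$,
\begin{equation}\label{eq:alpha}
 \iint|\omega U|\,d\xi d\eta\le C\|u\|\Big(\sum_{a}\Delta_a^{-1}\dist_a(F)^2\Big)^{1/2}.
\end{equation}

Let $\theta_R(\zeta)=\theta(\zeta/R)$, where $\theta\in C_0^\infty(\C^n)$ equals $1$ near $0$. The coefficients of $d\theta_R$ in our coframe are $O(\|L^{-1}\|/R)$. Repeat the preceding argument for the $b_k$, and use \eqref{eq:mean} and Stokes' formula. This gives
$$\Big|\int\theta_R\,d\beta\wedge\tau\Big|=\Big|\int d\theta_R\wedge\beta\wedge\tau\Big|
\le\frac CR\|u\|\Big(\iint\|L^{-1}\|^2|F|^2e^{-2h}\Delta\,d\xi d\eta\Big)^{1/2}.$$
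The last integral is finite by Lemma \ref{lem:metric}.d) and the decay of $e^{-h}F$. Now multiply \eqref{eq:cohom} by $\theta_R\tau$, integrate, and let $R\to\infty$. By \eqref{eq:inversion}, $|(u,g)|$ is bounded by the right-hand side of \eqref{eq:alpha}. Taking $u=\Pi g$ proves the proposition.\qed

\section{The Bergman projection revisited}\label{sec:6}

We can now supply the two proofs postponed in Section \ref{sec:3}.

\subsection{Commutators}

For $a\in\cA$ let $o_a=\sup_{\zeta\in B_a}\|\pi(\zeta)-\pi(a)\|\le1$.

\begin{lemma}\label{lem:comm}
With $C$ depending only on $\Omega$, $N$ and the Hilbert function of $P$,
\begin{equation}\label{eq:comm}
 \|\Pi x_jg\|^2\le C\sum_{a\in\cA}\|L_a\|^2o_a^2\,q_a(g)\qquad\text{for all }g\in H_P^\perp.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:planch} and the bound $\|L\|\le C(1+|\eta|)^{-\varepsilon}$, the right-hand side is a bounded quadratic form on $L^2$. So it suffices to consider $g=P(\partial)^*\psi$ with a test function $\psi$; such $g$ are dense in $H_P^\perp$. Then $F=\wh g=\wh\psi P\equiv0$, and the transform of $x_jg$ is $\partial_jF$. By Proposition \ref{prop:basic} and \eqref{eq:mean}, we only need to show that
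$$\dist_a(\partial_jF)\le C\|L_a\|\,o_a\,\|F\|_{a,3r/4}.$$
If $o_a\ge1/2$, this follows from Cauchy's estimate, \eqref{eq:weight} and
$$\partial_jF\equiv e^{m_a\cdot\zeta}\,\partial_j(e^{-m_a\cdot\zeta}F).$$
If $o_a<1/2$, then $P$ has constant rank on $B_a$. Its rows span a holomorphic subbundle $\mathcal R$ there, whose sheaf of sections is $\cO I$. Let $Q(\zeta)$ be the projection onto $\mathcal R(\zeta)$ along $\mathcal R(a)^\perp$. It is holomorphic. Since $\mathcal R(\zeta)$ is the annihilator of $\ker P(\zeta)$, we have $\|Q(\zeta)-Q(a)\|\le Co_a$. From $F=QF$ we obtain $\partial_jF\equiv(\partial_jQ)F$, and Cauchy's estimate for $Q$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Replace $o_a$ in \eqref{eq:comm} by its supremum over $s$. We claim that the resulting form equals $\|Kg\|^2$ with a compact operator $K$. By \eqref{eq:planch}, the cells contained in $\{|\eta|>T\}$ contribute at most $CT^{-2\varepsilon}\|g\|^2$. The remaining cells have bounded diameters and bounded real parts. Among them, $o_a\to0$ as $a\to\infty$ by \eqref{eq:slow}, and $\sum q_a(g)\le C_T\|g\|^2$. So our form is a norm limit of finite sums of compact forms, which proves the claim. Thus
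$$\|\Pi_sx_j(1-\Pi_s)v\|\le\|K(1-\Pi_s)v\|,$$
and by strong continuity this also holds at the ends of the interval. If $v_k$ tends weakly to zero, then so does $(1-\Pi_{s_k})v_k$. Hence $(\Pi_sx_j(1-\Pi_s))$ is a compact family. Subtracting its adjoint, we see that $([\Pi_s,x_j])$ is one. The Stone--Weierstrass theorem extends this to all $f\in C(\Ob)$.
\end{proof}

\subsection{Hypoelliptic systems}

If $B_a$ does not meet $V$, then $o_a=0$, and $\dist_a=0$ because $\cO I=\cO^N$ on $B_a$. So only cells meeting $V$ matter below. By Lemma \ref{lem:metric}.a), $|m(\eta)-x(\eta)|\le C|\eta|^{-\varepsilon}$.

\begin{proof}[Proof of Theorem \ref{thm:toeplitz}]
a) By Theorem \ref{thm:main}, $f\mapsto T_f$ induces a $*$-homomorphism from $C(\Ob)$ to the Calkin algebra of $H_P$. Both claims follow once its kernel is shown to be $\{f\mid f|_X=0\}$.

Let $\zeta_k\to\infty$ in $V$, with $x(\eta_k)\to x_0$. Let $u_k=e^{x\cdot\zeta_k}v_k$ be solutions of norm one. Then $|u_k|^2=p_{2\eta_k}$. The means of these densities tend to $x_0$, and their covariances tend to zero. So $u_k$ tends weakly to zero and $(T_fu_k,u_k)\to f(x_0)$. If $T_f$ is compact, then $f(x_0)=0$.

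For the converse it suffices to show that $\Pi f$ is compact for smooth $f$ vanishing near $X$. By Proposition \ref{prop:basic} and \eqref{eq:mean},
$$\|\Pi fg\|^2\le C\sum_{B_a\cap V\ne\emptyset}q_a(fg),\qquad g\in C_0^\infty(\Omega,\C^N).$$
Let $t>0$. On all but finitely many of these cells we have $\|L\|\le t$, and $m(\eta)$ keeps a fixed positive distance from $\mathrm{supp}\,f$. For $x\in\mathrm{supp}\,f$ this gives $|Y|\ge c/\|L\|$, and hence $e^{x\cdot\eta-h}\le C\|L\|^2\le Ct(1+|\eta|)^{-\varepsilon}$. By the identity in \eqref{eq:planch} and Lemma \ref{lem:shell}, these cells contribute at most $Ct\|g\|^2$. The finitely many other cells contribute a compact form. As $t$ is arbitrary, $\Pi f$ is compact.

b) For $T=1,2,4,\ldots$ let $V_T=\{\zeta\in V\mid T\le1+|\eta|<2T\}$, and let $\cA_T$ be the set of $a\in\cA$ whose cell meets $V_T$. For $\zeta\in V_T$ the Euclidean ball of radius $cT^\varepsilon$ about $\zeta$ lies in $B_\zeta$, so it meets a bounded number of the $B_a$. An irreducible component of $V$ of dimension $d'$ has volume at least $cR^{2d'}$ in a ball of radius $R$ centred on it, and at most $CR^{2d'}$ in any ball of radius $R$, cf.\ \cite{Chi}. Since $V_T\subset\{|\zeta|\le CT\}$, it follows that $\#\cA_T\le CT^{2d(1-\varepsilon)}$.

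Let $K_T$ be the positive operator with form $\sum_{a\in\cA_T}\|L_a\|^2q_a$. Its trace is at most $CT^{-2\varepsilon}\#\cA_T$. The cells involved lie in $\{|\eta|\le CT^n\}$, so \eqref{eq:planch} gives $\|K_T\|\le CT^{-2\varepsilon}\log(2T)$. For $p>2d(1-\varepsilon)/\varepsilon\ge2$ we obtain
$$\mathrm{tr}\,K_T^{p/2}\le CT^{2d(1-\varepsilon)-p\varepsilon}(\log2T)^{p/2}.$$
Thus $\sum_TK_T$ converges in $\mathscr L^{p/2}$, and Lemma \ref{lem:comm} shows that $[\Pi,x_j]\in\mathscr L^p$. By Duhamel's formula, the $\mathscr L^p$-norm of $[\Pi,e^{ix\cdot\xi}]$ is $O(|\xi|)$. Since we may assume that $f$ has compact support in $\R^n$, Fourier inversion completes the proof.
\end{proof}

\end{document}
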